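\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\renewcommand{\labelenumi}{(\alph{enumi})}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Orthogonality relations over finite rings]{Orthogonality relations for reductive groups over finite local rings}
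\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We modify the cohomological construction of Lusztig and Stasinski so that the
Deligne--Lusztig orthogonality relations hold for every reductive group over
every finite local ring, every maximal torus and every character. We give a
condition on the Borel subgroup under which the modified representations equal
the original ones. It can be met for all characters as soon as the Frobenius
fixes no root. We also show that some condition on the Borel subgroup is needed:
the scalar product formula can fail for the trivial character of an elliptic
torus over $\FF_q[\epsilon]/(\epsilon^2)$.
\end{abstract}

\maketitle

\section*{Introduction}

Lusztig \cite{Lu} extended the construction of \cite{DL} to reductive groups
over truncated power series rings, and Stasinski \cite{St} carried it over to
reductive group schemes over finite local rings. To a maximal torus $T$, the
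unipotent radical $U$ of a Borel subgroup containing it, and a character
$\theta$ of $T^F$, it attaches a virtual representation $R_{T,U}^\theta$ of the
finite group $G^F$. The main theorem of both papers is the scalar product formula
\[
\langle R_{T,U}^{\theta},R_{T',U'}^{\theta'}\rangle
=\#\{w\in W(T,T')^F\mid \theta\circ\Ad(\hat w)=\theta'\}\tag{$*$}
\]
for \emph{regular} $\theta$.

Much later work has aimed at removing the regularity hypothesis. That work takes
place over rings of integers of local fields, where it also covers parahoric
group schemes. Dudas and Ivanov \cite{DI} treated Coxeter tori. Chan \cite{Ch}
formulated $(*)$ as the Scalar Product Conjecture and noted that it fails for
split tori. Her Main Theorem asserts it for split-generic characters with a Howe
factorization; in particular for elliptic $T$, all $U$ and all $\theta$, if $p$
is not a torsion prime. Recently Liu, Nie and Yu \cite[Coroll.~1.2]{LNY} computed
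$\langle R_{T,U}^\theta,R_{T,U}^\theta\rangle$ for all $p$ and $\theta$, when $T$
is elliptic and $U$ is convex in the sense of \cite{IN,NTY}.

In this paper we work over an arbitrary finite local ring, with no restriction on
$p$ or $q$. The representation $R_{T,U}^\theta$ comes from the inverse image of
$F(U)$ under the Lang map. We define $\tilde R_T^\theta$ in the same way from the
inverse image of $UU^-$, and prove the following.
\begin{itemize}
\item Formula $(*)$ holds for \emph{all} tori and \emph{all} characters once one
or both of the representations are replaced by $\tilde R$
(Theorem~\ref{thm:main}(a)).
\item We have $R_{T,U}^\theta=\tilde R_T^\theta$, so that $(*)$ itself holds for
all $(T',U',\theta')$, if $U$ is \emph{$\theta$-admissible}
(Theorem~\ref{thm:main}(b)). This includes regular characters over principal ideal
rings, with any $U$, and elliptic tori with convex $U$. An admissible $U$ exists
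whenever $\theta$ is regular along the roots fixed by $F$. If $F$ fixes no root,
which is much weaker than ellipticity, this is no condition on $\theta$.
\item Formula $(*)$ is \emph{false} in general for elliptic $T$ and arbitrary $U$.
It fails for $\theta=1$ and a Weil restriction of $\GL_{10}$ over
$\FF_q[\epsilon]/(\epsilon^2)$, for every $q$ (Theorem~\ref{thm:counter}).
\end{itemize}

Two statements in the literature are affected. By the last result, the Main
Theorem of \cite{Ch} cannot hold for arbitrary Borel subgroups, and neither can
the theorem there that $R_{T,U}^\theta$ is independent of the level when $T$ is
elliptic. Secondly, the notion of regularity in \cite{St} is too weak when the
maximal ideal is not principal. Definition~\ref{def:regular} repairs it, and
Proposition~\ref{pro:split} shows that for split tori the repaired condition is
necessary and sufficient. For a general torus we do not determine all the $U$ for
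which $(*)$ holds. Nor do we treat general parahoric group schemes.

The first section fixes notation. The second contains the lemmas. We do not
stratify the variety $\Sigma$ of \cite{DL,Lu,St}. Instead we count its points by
Shintani descent, as Asai and Digne--Michel \cite{DM} did over fields, and this
leads to a trace of intertwining operators between principal series. The idea of
retaining only the image of the long intertwining operator is due to Dat
\cite{Dat} and to Crisp, Meir and Onn \cite{CMO}, who computed the intertwining
numbers of these images for the diagonal torus of $\GL_n$ over a finite ring.
Lemma~\ref{lem:kernel} is a form of \cite[Lemme~2.9]{Dat}, and
Lemma~\ref{lem:basis} is a one-sided version, for all reductive groups, of the
first theorem of \cite{CMO}. Lemma~\ref{lem:exist} uses the chambers in good
position of He and Nie \cite{HN}, as does \cite{NTY}. The last four lemmas prepare
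the counterexample and use only Lemma~\ref{lem:Shintani} from what precedes them.
They concern varieties attached to words in the simple reflections, which over a
field are those of \cite{BM,DMR}. The main results are in the final section.

\section{Notation}

Let $A_0$ be a finite commutative local ring with residue field $\FF_q$ of
characteristic $p$, and let $k=\overline{\FF}_q$. We assume that $A_0$ is not a
field, since that case is covered by \cite{DL}. Put
$A=A_0\otimes_{W(\FF_q)}W(k)$ and $A^{(n)}=A_0\otimes_{W(\FF_q)}W(\FF_{q^n})$.
Let $\mathbf G$ be a reductive group scheme over $A_0$. Through the Greenberg
functor, $G=\mathbf G(A)$ is a connected algebraic group over $k$ with a
Frobenius map $F$, and $G^{F^n}=\mathbf G(A^{(n)})$. We write $G_1=\mathbf G(k)$
and $G^1$ for the kernel of $G\to G_1$, and similarly for subgroups.

Let $\mathbf T,\mathbf T'$ be maximal tori of $\mathbf G$ defined over $A_0$, with
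groups of $A$-points $T,T'$. Let $\Phi$ be the set of roots of $\mathbf T$ over
$A$; it is permuted by $F$. A \emph{chamber} for $T$ is the group $U$ of
$A$-points of the unipotent radical of a Borel subgroup of $\mathbf G_A$
containing $\mathbf T_A$. We write $\Phi(U)$ for its set of roots and $U^-$ for
the opposite chamber. Chambers $U,V$ are \emph{adjacent} if
$\Phi(U)\setminus\Phi(V)$ has one element. A chamber $V$ is \emph{between} $U$ and
$U'$ if $\Phi(U)\cap\Phi(U')\subseteq\Phi(V)$. Every chamber is between $U$ and
$U^-$.

We use the following standard facts (see \cite[XX, XXII]{SGA3} and
\cite[\S2]{St}). A chamber is the product of its root subgroups, in any order.
The product map $U\times T\times U^-\to G$ is injective, and
$G^1=U^1T^1(U^-)^1$. For each root $\alpha$ there is a homomorphism
$\SL_2\to\mathbf G_A$ which restricts to parametrizations $p_{\pm\alpha}$ of the
root subgroups and to the coroot $\check\alpha$. Let $n_\alpha$ be the image of
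$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

Let $N(T,T')=\{g\in G\mid g^{-1}\mathbf T_Ag=\mathbf T'_A\}$ and
$W(T,T')=T\backslash N(T,T')$. This is the finite set called $W(T_1,T_1')$ in
\cite{St}. We choose a representative $\hat w$ of each $w$. Fix a prime $l\ne p$
and identify $\overline{\mathbb Q}_l$ with $\mathbb C$. For characters $\theta$ of
$T^F$ and $\theta'$ of $T'^F$, put
\[
W(\theta,\theta')=\{w\in W(T,T')^F\mid\theta\circ\Ad(\hat w)=\theta'\}.
\]

We write $H_c^*(X)=\sum_i(-1)^iH_c^i(X,\overline{\mathbb Q}_l)$. For a sequence
$\mathbf u=(U_1,\dots,U_m)$ of chambers for $T$, let
\[
S_{\mathbf u}=\{(g,u_1,\dots,u_m)\in G\times U_1\times\dots\times U_m\mid
g^{-1}F(g)=u_1\cdots u_m\}.
\]
An element $(g_1,t)\in G^F\times T^F$ acts by $g\mapsto g_1gt^{-1}$,
$u_i\mapsto tu_it^{-1}$. The $\theta$-isotypic part $R_{\mathbf u}^\theta$ of
$H_c^*(S_{\mathbf u})$ is a virtual representation of $G^F$. We set
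\[
R_{T,U}^\theta=R_{(FU)}^\theta,\qquad \tilde R_{T,U}^\theta=R_{(U,U^-)}^\theta .
\]
The first of these is the representation of \cite{Lu,St}.

Choose $n_0\geq1$ such that both tori split over $A^{(n_0)}$, and such that the
homomorphisms from $\SL_2$ and the representatives of $W(T,T)$ and $W(T,T')$ are
defined over $A^{(n_0)}$. The letter $n$ denotes a positive multiple of $n_0$.
Let $\theta_n=\theta\circ N_F^{F^n}$, where $N_F^{F^n}:T^{F^n}\to T^F$ is the norm
map; it is surjective. For $\alpha\in\Phi$, let $\chi_\alpha$ be the character
$\theta_n\circ\check\alpha$ of $(A^{(n)})^\times$. Let $I_\alpha$ be the largest
proper ideal $I$ of $A^{(n)}$ with $\chi_\alpha(1+I)=1$. It exists because
$1+I+I'=(1+I)(1+I')$.

\begin{defn}\label{def:regular}
A root $\alpha$ is \emph{$\theta$-regular} if $I_\alpha=0$. For a chamber $U$, let
$P(U)$ be the set of roots in $\Phi(U)$ that are not $\theta$-regular, and let
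\[
P_i(U)=P(U)\cap P(FU)\cap\dots\cap P(F^iU).
\]
We call $U$ \emph{$\theta$-admissible} if $P_i(U)=\emptyset$ for large $i$, and
for every $i\ge0$ there is a chamber $V_i$ with $P_i(U)=P(U)\cap P(V_i)$.
\end{defn}

Regularity does not depend on $n$ (Lemma~\ref{lem:ideal}), and the set of
$\theta$-regular roots is stable under $F$ and $-1$. If the maximal ideal of $A_0$
is principal, then $\theta$ is regular in the sense of \cite{Lu,St} exactly when
all roots are $\theta$-regular.

Finally, let $\cE$ be the ring of functions $n\mapsto\sum_ic_i\lambda_i^{n/n_0}$
(finite sums, with $c_i\in\mathbb C$ and $\lambda_i\in\mathbb C^\times$). By linear
independence of characters, sending such a function to $\sum_ic_i$ defines a ring
homomorphism $\ev:\cE\to\mathbb C$. Let $X$ be a variety and $g$ an automorphism of
finite order, both defined over $\FF_{q^{n_0}}$. By Grothendieck's trace formula,
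$n\mapsto|X^{gF^n}|$ lies in $\cE$, and its image under $\ev$ is the Lefschetz
number $\mathcal L(g,X)$. This is an integer, equal to $\mathcal L(g^{-1},X)$
\cite[3.3]{DL}.

\section{Lemmas}

\begin{lem}\label{lem:ideal}
The ideal $I_\alpha$ of $A^{(n)}$ is generated by the corresponding ideal of
$A^{(n_0)}$. Whether $\chi_\alpha$ is trivial does not depend on $n$.
\end{lem}

\begin{proof}
The character $\chi_\alpha$ for $n$ is the one for $n_0$ composed with the norm of
the Galois extension $A^{(n)}/A^{(n_0)}$. So $I_\alpha$ is Galois stable, and by
descent it has the form $IA^{(n)}$ for an ideal $I$ of $A^{(n_0)}$. The norm is
surjective on units, and maps $1+IA^{(n)}$ onto $1+I$ for every proper ideal $I$.
Both assertions follow.
\end{proof}

\begin{lem}\label{lem:Shintani}
Let a connected algebraic group $J$ act on a variety $Y$, over $\FF_q$. Let $Z$ be
a $J$-variety and $\pi_0,\pi_1:Z\to Y$ equivariant morphisms, over
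$\FF_{q^{n_0}}$. Put $X=\{z\in Z\mid\pi_1(z)=F(\pi_0(z))\}$. Let $\eta$ and
$\eta_n$ be linear characters of $J^F$ and $J^{F^n}$ such that
$\eta_n(aF(a)^{-1})=\eta(a^{-1}F^n(a))^{-1}$ whenever $a^{-1}F^n(a)\in J^F$. Then
the function
\[
n\longmapsto|J^{F^n}|^{-1}\sum_{\tau\in J^{F^n}}\eta_n(\tau)^{-1}\,
\#\{z\in Z^{F^n}\mid\pi_1(z)=\tau F(\pi_0(z))\}
\]
lies in $\cE$. Its image under $\ev$ is the multiplicity of $\eta$, and also of
$\eta^{-1}$, in $H_c^*(X)$.
\end{lem}

\begin{proof}
For $a\in J$ put $j=a^{-1}F^n(a)$ and $\tau=aF(a)^{-1}$. Then $j\in J^F$ if and
only if $\tau\in J^{F^n}$. In that case $x\mapsto ax$ is a bijection from
$X^{jF^n}$ to the set counted in the sum. By Lang's theorem each $j\in J^F$ arises
from $|J^{F^n}|$ elements $a$, and each $\tau\in J^{F^n}$ from $|J^F|$ elements.
So the function equals $|J^F|^{-1}\sum_j\eta(j)|X^{jF^n}|$. Now apply $\ev$.
\end{proof}

The hypothesis on $\eta_n$ holds if $J$ is commutative and
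$\eta_n=\eta\circ N_F^{F^n}$. It also holds if $\eta=\psi\circ\mu$ and
$\eta_n=\psi\circ\mathrm{Tr}_{\FF_{q^n}/\FF_q}\circ\mu$, for a homomorphism
$\mu:J\to\mathbb G_a$ over $\FF_q$ and a character $\psi$ of $\FF_q$.

\medskip

We next work in the group algebra $\cB=\mathbb C[G^{F^n}]$. For a subgroup $H$ of
$G$, let $e_H\in\cB$ be the average of the elements of $H\cap G^{F^n}$. Let
$e=|T^{F^n}|^{-1}\sum_t\theta_n(t)^{-1}t$. It commutes with $e_H$ if $T^{F^n}$
normalizes $H$. For a chamber $U$ put $E_U=ee_U$. Left multiplication by $E_U$ is
an orthogonal projection of $\cB$. If $V$ is between $U$ and $U'$, then
$V=(V\cap U)(V\cap U^-)$ and $V\cap U^-\subseteq U'$. Therefore
\begin{equation}\label{eq:between}
E_UE_VE_{U'}=E_UE_{U'}\qquad\text{if $V$ is between $U$ and $U'$.}
\end{equation}

\begin{lem}\label{lem:rank1}
Let $U,V$ be adjacent, with $\alpha\in\Phi(V)$ and $-\alpha\in\Phi(U)$. Let $e_I$
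be the average of $p_\alpha(I_\alpha)$. Then $e_I$ commutes with $E_U$, and
\[
E_UE_VE_U=c_\alpha E_Ue_I+d_\alpha E_Un_\alpha e_U .
\]
Here $c_\alpha=|I_\alpha|/|A^{(n)}|$, and $d_\alpha$ is $1-q^{-n}$ if
$\chi_\alpha=1$ and $0$ otherwise. As functions of $n$ these lie in $\cE$, with
$\ev c_\alpha=1$ and $\ev d_\alpha=0$.
\end{lem}

\begin{proof}
Let $e_\pm$ be the averages of the root subgroups for $\pm\alpha$, and let $\fm$ be
the maximal ideal of $A^{(n)}$. We have $e_U=e_-e_{U\cap V}$ and
$e_V=e_+e_{U\cap V}$, and $U\cap V$ is normalized by $T$ and by both root
subgroups. So we may replace $e_U,e_V$ by $e_-,e_+$.

For $a\in\fm$, $b\in A^{(n)}$ and $u=1+ab$, a calculation in $\SL_2$ gives
\[
p_\alpha(a)p_{-\alpha}(b)=\check\alpha(u)\,p_{-\alpha}(ub)\,p_\alpha(a/u).
\]
The map $(a,b)\mapsto(a/u,ub)$ preserves $ab$, so it permutes $I\times A^{(n)}$ for
every proper ideal $I$. Summing over $I_\alpha\times A^{(n)}$ gives
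$ee_Ie_-=ee_-e_I$. Summing over $\fm\times A^{(n)}$ gives
\[
\sum_{a\in\fm}ee_-p_\alpha(a)e_-
=\sum_{a\in\fm}\Bigl(|A^{(n)}|^{-1}\sum_b\chi_\alpha(1+ab)\Bigr)ee_-p_\alpha(a)
=|I_\alpha|\,ee_-e_I,
\]
because $\chi_\alpha$ is trivial on the group $1+aA^{(n)}$ exactly when
$a\in I_\alpha$. If $a$ is a unit, then
$p_\alpha(a)=p_{-\alpha}(1/a)\check\alpha(a)n_\alpha p_{-\alpha}(1/a)$, so
$ee_-p_\alpha(a)e_-=\chi_\alpha(a)ee_-n_\alpha e_-$. Averaging over all $a$ gives
the formula. The last assertion follows from Lemma~\ref{lem:ideal}.
\end{proof}

For a chamber $U$ define the right ideal
\[
K_U=\{y\in E_U\cB\mid E_{U^-}y=0\}.
\]
Since $F(e)=e$, we have $F(K_U)=K_{FU}$. In the situation of
Lemma~\ref{lem:rank1}, the element $e_I$ commutes with $E_U$ and
$E_{U^-}e_I=E_{U^-}$. Hence
\begin{equation}\label{eq:inK}
E_U(1-e_I)\in K_U .
\end{equation}

\begin{lem}\label{lem:kernel}
Let $U,V$ be chambers and $y\in E_U\cB$. Then $y\in K_U$ if and only if
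$E_Vy\in K_V$.
\end{lem}

\begin{proof}
By \eqref{eq:between}, $E_{V^-}E_Vy=E_{V^-}E_{U^-}E_VE_Uy=E_{V^-}E_{U^-}y$. This
vanishes if $y\in K_U$. Conversely, if it vanishes then
$E_UE_{U^-}y=E_UE_{V^-}E_{U^-}y=0$, and so
$\|E_{U^-}y\|^2=\langle y,E_UE_{U^-}y\rangle=0$.
\end{proof}

\begin{lem}\label{lem:straighten}
For any chambers $V_0,\dots,V_s$ there are functions $c_\nu\in\cE$, indexed by
$\nu\in N(T,T)^{F^{n_0}}$, with $\ev c_1=1$ and $\ev c_\nu=0$ for $\nu\ne1$, such
that for all $n$
\[
E_{V_0}E_{V_1}\cdots E_{V_s}\equiv\sum_\nu c_\nu(n)\,E_{V_0}\nu e_{V_s}
\pmod{K_{V_0}}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:between} we may insert minimal galleries, and so assume that
consecutive chambers are adjacent. We use induction on $s$. Since
$E_{V_0}\nu e_{V_s}e_{V_{s+1}}=E_{V_0}E_{\nu V_s\nu^{-1}}E_{\nu V_{s+1}\nu^{-1}}\nu$,
it suffices to treat a product $E_{V_0}E_VE_U$ with $U,V,\alpha$ as in
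Lemma~\ref{lem:rank1}.

If $\alpha\in\Phi(V_0)$, then $V$ is between $V_0$ and $U$, and the product is
$E_{V_0}e_U$. Otherwise $U$ is between $V_0$ and $V$, and the product is
$E_{V_0}E_UE_VE_U$. In this case
\[
E_{V_0}E_Un_\alpha e_U=E_{V_0}E_UE_Vn_\alpha=E_{V_0}E_Vn_\alpha
=E_{V_0}n_\alpha e_U .
\]
By Lemma~\ref{lem:rank1}, \eqref{eq:inK} and Lemma~\ref{lem:kernel}, the product is
therefore congruent to $c_\alpha E_{V_0}e_U+d_\alpha E_{V_0}n_\alpha e_U$.
\end{proof}

\begin{lem}\label{lem:basis}
Let $U$ be a chamber for $T$ and $V$ a chamber for $T'$. The elements
$E_U\hat we_V$, for $w\in W(T,T')$, give a basis of $E_U\cB e_V/K_Ue_V$.
\end{lem}

\begin{proof}
Multiplying on the right by some $\hat w^{-1}$, we may assume that $T'=T$. In this
proof all groups are groups of $F^n$-fixed points.

Let $L(U,V)$ be the span of $K_U$ and the elements $E_U\hat we_V$. For any chamber
$U_1$, Lemmas~\ref{lem:kernel} and \ref{lem:straighten} give
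$E_{U_1}L(U,V)\subseteq L(U_1,V)$. Thus $E_UE_{U_1}$ induces an injective
endomorphism of the finite dimensional space $E_U\cB/K_U$ which preserves
$L(U,V)/K_U$. It follows that
\begin{equation}\label{eq:descend}
y\in E_U\cB\ \text{ and }\ E_{U_1}y\in L(U_1,V)\quad\Longrightarrow\quad
y\in L(U,V).
\end{equation}

We show that $E_Uge_V\in L(U,V)$ for every $g$. By the Bruhat decomposition of
$G_1$, we have $g\in UG^1\nu V$ for some $\nu\in N(T,T)$. Replacing $g$ and $V$ by
$g\nu^{-1}$ and $\nu V\nu^{-1}$, we may assume that $g\in UG^1V$. We use induction
on $|\Phi(U)\cap\Phi(V)|$. If $V=U^-$, then $g\in UTV$ and the claim is clear.
Otherwise some simple root of $U$ lies in $\Phi(V)$. Let $U_1$ be the chamber
adjacent to $U$ which does not contain that root. Then $Ug\subseteq U_1G^1V$, so
$E_{U_1}E_Uge_V\in L(U_1,V)$ by induction, and \eqref{eq:descend} applies.

Now suppose that $y=\sum_wa_wE_U\hat we_V\in K_U$, with some $a_w\neq0$. Let $d$
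denote gallery distance. Among the $w$ with $a_w\ne0$ choose one for which
$d(U,\hat wV\hat w^{-1})$ is maximal. Multiplying by $\hat w^{-1}$, we may assume
that it is $w=1$. Let $\delta:\cB\to\mathbb C$ be the coefficient of the identity;
it is a trace. Since $E_{V^-}y\in K_{V^-}$,
\[
\delta(E_{V^-}y)=\delta(E_{V^-}ye_V)=\delta(e_VE_{V^-}y)=0.
\]
On the other hand $\delta(E_{V^-}E_Ue_V)=\delta(ee_{V^-}e_V)\ne0$. So there is
$w\ne1$ with $a_w\ne0$ and $\delta(E_{V^-}E_U\hat we_V)\ne0$. Then
$u\hat w\in V^-TV$ for some $u\in U$.

Let $B,C,C^-$ be the Borel subgroups of $G_1$ belonging to $U,V,V^-$. The
conjugate $C'$ of $C$ by $u\hat w$ is opposite to $C^-$, and its position relative
to $B$ is that of $\hat wC\hat w^{-1}$. Hence
\[
|\Phi(U)|=d(C^-,C')\le d(C^-,B)+d(B,C')\le d(C^-,B)+d(B,C)=|\Phi(U)|.
\]
So the lengths add, and $\pos(C^-,B)\pos(B,C')$ is the longest element, as is
$\pos(C^-,B)\pos(B,C)$. Thus $\pos(B,\hat wC\hat w^{-1})=\pos(B,C)$. This gives
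$w=1$, a contradiction.
\end{proof}

We write $x\sim y$ if $x$ is a non-zero scalar multiple of $y$.

\begin{lem}\label{lem:thetabetween}
If $P(U)\cap P(U')\subseteq P(V)$, then $E_UE_VE_{U'}\sim E_UE_{U'}$.
\end{lem}

\begin{proof}
We first show that if $P(V)=P(V')$, then for every $U$
\begin{equation}\label{eq:same}
E_UE_VE_{V'}\sim E_UE_{V'}\quad\text{and}\quad E_{V'}E_VE_U\sim E_{V'}E_U .
\end{equation}
The second relation is the adjoint of the first. A minimal gallery from $V$ to
$V'$ crosses only walls of $\theta$-regular roots, so for the first we may assume
that $V,V'$ are adjacent across such a root $\alpha$. As $A_0$ is not a field,
$\chi_\alpha\ne1$, and Lemma~\ref{lem:rank1} gives $E_{V'}E_VE_{V'}\sim E_{V'}$.
If $V$ is between $U$ and $V'$, we use \eqref{eq:between}. If not, $V'$ is between
$U$ and $V$, and $E_UE_VE_{V'}=E_UE_{V'}E_VE_{V'}\sim E_UE_{V'}$.

By \eqref{eq:same}, the conclusion of the lemma holds if $P(U)=P(V)$. Its truth is
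also unchanged if $U$ is replaced by a chamber with the same set $P(U)$, as one
sees by left multiplication. We use induction on $|P(U)\setminus P(V)|$. Moving $U$
along a minimal gallery towards $V$, we may assume that $U$ is adjacent to a
chamber $U_1$ across a root $\alpha\in P(U)\setminus P(V)$. By hypothesis
$\alpha\notin\Phi(U')$. So $U_1$ is between $U$ and $V$, and also between $U$ and
$U'$. Moreover $P(U_1)\cap P(U')\subseteq P(V)$. By induction,
\[
E_UE_VE_{U'}=E_UE_{U_1}E_VE_{U'}\sim E_UE_{U_1}E_{U'}=E_UE_{U'}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:nilpotent}
If $U$ is $\theta$-admissible, then $E_UE_{FU}\cdots E_{F^dU}K_{F^dU}=0$ for large
$d$.
\end{lem}

\begin{proof}
Take $V_i$ as in Definition~\ref{def:regular}, with $V_0=U$. We claim that
\[
P(U)\cap P(V_{i+1})\subseteq P(FU),\qquad P(FU)\cap P(FV_i)\subseteq P(V_{i+1}).
\]
The first inclusion is clear. Let $\alpha\in P(FU)\cap P(FV_i)=F(P_i(U))$. If
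$\alpha\in P(U)$, then $\alpha\in P_{i+1}(U)\subseteq P(V_{i+1})$. If not, then
$-\alpha$ lies in $P(U)$ but not in $P_{i+1}(U)$, so $-\alpha\notin P(V_{i+1})$.
This proves the claim. Lemma~\ref{lem:thetabetween} now gives
\[
E_UE_{FU}E_{FV_i}\sim E_UE_{FU}E_{V_{i+1}}E_{FV_i}\sim E_UE_{V_{i+1}}E_{FV_i}.
\]
It follows that $E_UE_{FU}\cdots E_{F^iU}\sim E_UE_{V_i}z_i$, where $z_i$ is a
product of elements $E_V$. Indeed, to pass from $i$ to $i+1$ we apply $F$ and
multiply on the left by $E_U$.

If $P_d(U)=\emptyset$, then $E_UE_{V_d}\sim E_UE_{V_d^-}E_{V_d}$ by
Lemma~\ref{lem:thetabetween}, and this kills $K_{V_d}$. Finally,
$E_{V_d}z_dK_{F^dU}\subseteq K_{V_d}$ by Lemma~\ref{lem:kernel}.
\end{proof}

\begin{lem}\label{lem:exist}
There is a chamber $U$, depending only on $T$, which is $\theta$-admissible for
every $\theta$ such that all roots fixed by $F$ are $\theta$-regular.
\end{lem}

\begin{proof}
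Let $\sigma$ be the automorphism of finite order of
$X_*(\mathbf T)\otimes\mathbb R$ induced by $F$. Decompose this space as
$X_1\oplus\dots\oplus X_s\oplus X_{s+1}$, where $X_{s+1}$ is the fixed space, and
for $j\le s$ the eigenvalues of $\sigma$ on $X_j$ are $\exp(\pm\sqrt{-1}\phi_j)$
with $0<\phi_j\le\pi$. Choose $v_j\in X_j$ so that every root which is not
identically zero on $X_j$ is non-zero on each of the finitely many $\sigma^hv_j$.
Let $\Phi(U)$ consist of the roots $\alpha$ for which the first non-zero number
among $\alpha(v_1),\dots,\alpha(v_{s+1})$ is positive. Then $F^hU$ is defined in
the same way by the vectors $\sigma^hv_j$. Define $V_i$ by keeping $v_{s+1}$ and
replacing each other $v_j$ by $\sigma^iv_j$ if $i\phi_j<\pi$, and by $-v_j$
otherwise.

Let $\alpha\in P(U)$. It is not fixed by $F$, so the first $X_j$ on which it is
non-zero has $j\le s$. We have $\alpha(\sigma^hv_j)=\rho\cos(h\phi_j+\beta)$ with
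$\rho>0$ and $|\beta|<\pi/2$. These numbers are positive for all $0\le h\le i$ if
and only if $i\phi_j<\pi$ and $\alpha(\sigma^iv_j)>0$, that is, if and only if
$\alpha\in\Phi(V_i)$. For large $i$ this never happens.
\end{proof}

The remaining lemmas serve the counterexample. Here the ground field is $\FF_Q$,
for an arbitrary power $Q$ of $p$. Its Frobenius map is written $\varphi$, and
$n_0=1$. Let $\fo=k[t]/(t^2)$ and $\Lambda=\fo x_1\oplus\dots\oplus\fo x_5$, and
put $y_i=tx_i$. Let $\Omega$ be the variety of complete flags
$\Lambda_1\subset\dots\subset\Lambda_{10}=\Lambda$ of $t$-stable $k$-subspaces. Put
$\Lambda_0=0$.

Let $H$ be the group of $h\in\GL_5(\fo)$ which are upper unitriangular modulo $t$.
We write $E_{ij}$ for the matrix unit sending $x_j$ to $x_i$. For $h=h^0+th^1\in H$
put
\[
\kappa(h)=h^0_{12}+h^0_{23}+h^0_{34}+h^0_{45}+h^1_{51}.
\]
In the ordered basis $y_1,\dots,y_5,x_1,\dots,x_5$, the group $H$ lies in the upper
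unitriangular group $U_0$ of $\GL_{10}(k)$. The summands of $\kappa$ are entries
just above the diagonal: $h^0_{i,i+1}$ occurs at both $(y_i,y_{i+1})$ and
$(x_i,x_{i+1})$, and $h^1_{51}$ at $(y_5,x_1)$. In particular $\kappa$ is a
homomorphism.

Fix a non-trivial character $\psi$ of $\FF_Q$ and let
$\psi_n=\psi\circ\mathrm{Tr}_{\FF_{Q^n}/\FF_Q}$. Let $M_n$ be the space of functions
$f$ on $\Omega(\FF_{Q^n})$ with $f(h\omega)=\psi_n(\kappa(h))f(\omega)$ for all
$h\in H(\FF_{Q^n})$. For $1\le i\le9$ define an operator on $M_n$ by
$(\sT_if)(\omega)=\sum f(\omega')$, the sum being over the
$\omega'\in\Omega(\FF_{Q^n})$ that differ from $\omega$ exactly in the $i$th
member. These operators commute with $\varphi:f\mapsto f\circ\varphi^{-1}$.

For a word $\mathbf i=(i_1,\dots,i_s)$ in $1,\dots,9$, let $X_{\mathbf i}$ be the
variety of sequences $(\ff_0,\dots,\ff_s)$ of complete flags of free direct
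summands of the $k[\epsilon]/(\epsilon^2)$-module
$\Lambda\otimes_kk[\epsilon]/(\epsilon^2)$, subject to two conditions. First,
$\ff_{j-1}$ and $\ff_j$ differ only in the $i_j$th member, and differ there
already modulo $\epsilon$. Second, $\ff_s=\varphi(\ff_0)$. Let
$J=H\ltimes(1+\epsilon\,\mathrm{End}_k\Lambda)$. Since $H$ commutes with $t$, the
formula $\mu(h(1+\epsilon Y))=\kappa(h)+\tr(tY)$ defines a homomorphism
$J\to\mathbb G_a$.

\begin{lem}\label{lem:multiplicity}
The function $n\mapsto\tr(\sT_{i_1}\cdots\sT_{i_s}\varphi,M_n)$ lies in $\cE$. Its
image under $\ev$ is the multiplicity of the character $\psi\circ\mu$ of
$J^\varphi$ in $H_c^*(X_{\mathbf i})$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:Shintani} to the variety of sequences satisfying the first
condition, with $\pi_0=\ff_0$, $\pi_1=\ff_s$ and $\eta=\psi^{-1}\circ\mu$. The
function there is the trace of $\sT'_{i_1}\cdots\sT'_{i_s}\varphi$ on the space
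$M_n'$ of $(J(\FF_{Q^n}),\psi_n\circ\mu)$-equivariant functions on flags over
$\FF_{Q^n}[\epsilon]/(\epsilon^2)$. Here $\sT'_i$ sums over the flags related to a
given one as in the first condition.

Every flag has the form $(1+\epsilon Y)\omega$ with $\omega$ a constant flag. Let
$\mathfrak b_\omega$ be the algebra of endomorphisms preserving $\omega$. Then
$\tr(t\mathfrak b_\omega)=0$ if and only if $\omega\in\Omega$. So restriction to
constant flags identifies $M_n'$ with $M_n$.

Suppose that $\omega,\omega'\in\Omega$ differ exactly in the $i$th member. The sum
defining $(\sT'_if)(\omega)$ contains $Q^n$ lifts of $\omega'$. They have the form
$(1+\epsilon Y)\omega'$ with $Y\in\mathfrak b_\omega+\mathfrak b_{\omega'}$, so $f$
takes the value $f(\omega')$ on each of them. Hence $\sT_i'=Q^n\sT_i$, and
$\ev(Q^n)=1$.
\end{proof}

We identify a coordinate flag with an ordering of the basis, that is, with a
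bijection $\omega:\{1,\dots,10\}\to\{y_1,\dots,x_5\}$. The relative position of two
such flags is $\omega^{-1}\omega'\in S_{10}$. Let $s_i=(i,i+1)$. Let
$O\subset\Omega$ be the set of flags with
$t\Lambda_{i+1}\not\subseteq\Lambda_{i-1}$ for $i=2,4,6,8$. It contains
\begin{align*}
\omega_2&=(y_2,\ y_1,x_1,\ y_5,x_5,\ y_4,x_4,\ y_3,x_3,\ x_2),\\
\omega_3&=(y_3,\ y_2,x_2,\ y_1,x_1,\ y_5,x_5,\ y_4,x_4,\ x_3),\\
\omega_4&=(y_4,\ y_3,x_3,\ y_2,x_2,\ y_1,x_1,\ y_5,x_5,\ x_4).
\end{align*}
Let $B_a$ be the stabilizer of $\omega_a$ in $\GL_{10}(k)$. An element of $B_a$ has
entry zero at $(v,v')$ if $v'$ precedes $v$ in $\omega_a$. In each $\omega_a$, the
vector $x_1$ precedes $y_5$, and for each $i$ either $y_{i+1}$ precedes $y_i$ or
$x_{i+1}$ precedes $x_i$. So $\kappa$ vanishes on $H\cap B_a$. This group is
defined by linear equations, hence connected. There is thus a unique $f_a\in M_n$
supported on $H\omega_a$ with $f_a(\omega_a)=1$. It is fixed by $\varphi$.

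\begin{lem}\label{lem:three}
The functions $f_2,f_3,f_4$ form a basis of the space of functions in $M_n$ that
are supported on $O$.
\end{lem}

\begin{proof}
They are independent, since the $\omega_a$ lie in different $U_0$-orbits. Let
$f\in M_n$ and $\omega=(\Lambda_i)\in O(\FF_{Q^n})$ with $f(\omega)\ne0$. We work
over $\FF_{Q^n}$, and must show that $\omega\in H\omega_a$ for some $a$.

Each $\Lambda_{2j+1}/\Lambda_{2j-1}$ is free of rank one over $\fo$. Lifts of
generators span a flag of free direct summands of $\Lambda$, of ranks $1$ to $4$,
which meet $\Lambda_1$ trivially. By the Bruhat decomposition, an element of $H$
moves this flag to a coordinate flag. So we may assume that
\[
\Lambda_{2j+1}=\Lambda_1+\fo x_{b_1}+\dots+\fo x_{b_j},\qquad
\Lambda_{2j}=\Lambda_{2j-1}+t\Lambda_{2j+1}.
\]
Here $b_1\prec b_2\prec b_3\prec b_4\prec a$ is an ordering of $\{1,\dots,5\}$, and
$\Lambda_1$ is spanned by $v=\sum_iv_iy_i$ with $v_a=1$. Applying
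$1-\sum_{j<a}v_jE_{ja}$, we may also assume that $v_j=0$ for $j<a$.

If $Yv=0$ and $Yx_{b_j}\in\Lambda_{2j+1}$ for all $j$, then the elements
$1+\gamma Y$, for scalars $\gamma$, stabilize $\omega$. If they lie in $H$, then
$\kappa$ must vanish on them, because $f(\omega)\ne0$. We use this four times.

Taking $Y=tE_{51}$ shows that $1\prec5$, so $a\ne1$. Taking $Y=t\sum_iv_iE_{i1}$
shows that $v_5=0$, so $a\ne5$. Taking $Y=E_{i,i+1}$ shows that
\begin{equation}\label{eq:descent}
v_{i+1}=0\quad\Longrightarrow\quad i+1\prec i .
\end{equation}
Hence $a-1\prec\dots\prec1\prec5$. Finally suppose that $j>a+1$, $v_j=0$ and
$1\prec j$. By \eqref{eq:descent} we have $j\prec j-1$, so $a-1\prec j-1$. Taking
$Y=E_{a-1,j-1}-v_{j-1}E_{a-1,a}$ shows that $v_{j-1}=0$. By descending induction
from $j=5$ we get $v=y_a$ and $5\prec\dots\prec a+1$. Thus $\omega=\omega_a$.
\end{proof}

For $w\in S_{10}$ let $\sT_w$ be the product of the $\sT_i$ along a reduced word.
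A minimal gallery of given type between two flags is unique, so it is fixed by
$1+t$ if its ends are. Hence $(\sT_wf)(\omega)$ is the sum of $f(\omega')$ over the
$\omega'\in\Omega(\FF_{Q^n})$ with $\pos(\omega,\omega')=w$. Put
$[w]_{ab}=(\sT_wf_b)(\omega_a)$. This is an exponential sum, so it lies in $\cE$ by
the trace formula. The same holds with any product of the $\sT_i$ in place of
$\sT_w$.

\begin{lem}\label{lem:entries}
The following holds:
\begin{enumerate}
\item For odd $i$, the matrix $([s_i]_{ab})$ is diagonal. Its entry $[s_i]_{aa}$ is
$-1$ if $i\in\{1,9\}$ or $\omega_a(i)=x_1$, and is $Q^n-1$ otherwise.
\item Suppose that $y_{j+1},x_{j+1},y_j,x_j$ occupy the places $i,\dots,i+3$ of
$\omega_a$, and let $w=(i,i+2)(i+1,i+3)$. Then $[w]_{aa}=-Q^n$.
\item If $\{a,b\}=\{2,4\}$ and $w=\omega_a^{-1}\omega_b$, then $\ev[w]_{ab}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a). The flags in position $s_i$ to $\omega_a$ are $\omega_as_i$, which is
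not in $O$, and $(1+\gamma Y)\omega_a$ for $\gamma\ne0$. Here $Y=E_{a-1,a}$ if
$i=1$, and $Y=E_{a,a+1}$ if $i=9$. In the other cases $Y=tE_{j'j}$, where
$x_j,y_{j'}$ occupy the places $i,i+1$. We have $\kappa(1+\gamma Y)=\gamma$ in the
cases listed, and $\kappa(1+\gamma Y)=0$ otherwise. Now sum over $\gamma$.

We prove (b). A flag of $\Omega$ in position $w$ to $\omega_a$ is determined by a
$t$-stable complement of $\fo x_{j+1}$ in $\Lambda_{i+3}/\Lambda_{i-1}$. These
complements are the modules $\fo(x_j+\rho x_{j+1})$ with $\rho\in\fo$. If
$\rho\in t\fo$, the flag is $(1+\rho E_{j+1,j})\omega_aw$, which lies in
$H\omega_aw$ and so not in $H\omega_a$. If $\rho$ is a unit, the flag is
$(1+\rho^{-1}E_{j,j+1})\omega_a$. Writing $\rho^{-1}=\gamma+t\gamma'$, we get
$[w]_{aa}=\sum_{\gamma\ne0}\sum_{\gamma'}\psi_n(\gamma)=-Q^n$.

We prove (c). The number $[w]_{ab}$ is the sum of $f_b$ over the $\FF_{Q^n}$-points
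of $Z=H\omega_b\cap B_a\omega_b$. Let $\lambda(z)=\mathrm{diag}(z^9,\dots,z,1)$. It
normalizes $H$, and $U_0$ is the set of $g$ with
$\lim_{z\to0}\lambda(z)g\lambda(z)^{-1}=1$.

Suppose that $h\in H$ and $h\omega_b\in Z$, so that $h\in B_aB_b$. Multiplication
is an isomorphism of varieties $U'\times B_b\to B_aB_b$, where $U'$ is the product
of the root subgroups of $B_a$ that are not in $B_b$. It commutes with conjugation
by $\lambda$. So the two factors of $h$ also tend to $1$, and
$h\in(U_0\cap B_a)(U_0\cap B_b)$. Now in each of the pairs
\[
(y_1,y_2),\quad(x_2,x_3),\quad(y_3,y_4),\quad(x_4,x_5),\quad(y_5,x_1)
\]
the second vector precedes the first in \emph{both} $\omega_2$ and $\omega_4$. The
corresponding matrix entries therefore vanish on $B_2$ and $B_4$. They are additive
on $U_0$, so they vanish at $h$. Their sum is $\kappa(h)$.

Thus $f_b=1$ on $Z$, and $\ev[w]_{ab}$ is the Euler characteristic of $Z$. It equals
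that of the fixed point set of the torus $\lambda(\mathbb G_m)$ in $Z$. The only
fixed point in the Schubert cell $B_a\omega_b$ is $\omega_b$, and this proves (c).
\end{proof}

\begin{lem}\label{lem:word}
There is an integer $m$ with the following property. For every prime power $Q$
there is a word $\mathbf i=(i_1,\dots,i_s)$, with $s\le m$, such that
$s_{i_1}\cdots s_{i_s}$ is a $10$-cycle and $\psi\circ\mu$ has non-zero
multiplicity in $H_c^*(X_{\mathbf i})$.
\end{lem}

\begin{proof}
Consider non-commutative polynomials in $\sT_1,\dots,\sT_9$ with coefficients in
$\cE$. We say that such a polynomial has \emph{type} $w\in S_{10}$ if $\ev$ kills
the coefficient of every monomial $\sT_{i_1}\cdots\sT_{i_s}$ with
$s_{i_1}\cdots s_{i_s}\ne w$. Types multiply, and $\sT_w$ has type $w$.

The line of flags obtained by varying $\Lambda_i$ in a flag $\omega\in\Omega$ lies
in $\Omega$ if $t\Lambda_{i+1}\subseteq\Lambda_{i-1}$, and meets $\Omega$ only in
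$\omega$ otherwise. So $Q^{-n}\sT_i^2-(1-Q^{-n})\sT_i$, which has type $1$, acts as
multiplication by the characteristic function of the condition
$t\Lambda_{i+1}\subseteq\Lambda_{i-1}$. Consequently multiplication by the
characteristic function of $O$ is given by a polynomial $\Pi$ of type $1$. By
Lemma~\ref{lem:three}, the image of $\Pi$ has basis $f_2,f_3,f_4$.

For a polynomial $D$, let $\overline D$ be the $3\times3$ matrix obtained by
applying $\ev$ to the matrix of $\Pi D\Pi$ in this basis. Then
$\overline{D\Pi D'}=\overline D\,\overline{D'}$. Put $\Pi_2=(\Pi\sT_3\Pi)^2$ and
$\Pi_4=(\Pi\sT_7\Pi)^2$. These have type $1$. By Lemma~\ref{lem:entries}(a),
$\overline{\Pi}_a$ is the diagonal matrix unit at $(a,a)$.

Let $\Delta$ be the set of permutations $\omega_2w\omega_2^{-1}$ of the basis, where
$w$ is the type of some $D$ with $\overline D_{22}\ne0$. The polynomials $D\Pi_2D'$
show that $\Delta$ is closed under multiplication, so it is a group. Suppose that
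$D$ has type $w$ and $\overline D_{44}\ne0$, and put $v=\omega_2^{-1}\omega_4$. By
Lemma~\ref{lem:entries}(c), the polynomial $\sT_v\Pi_4D\Pi_4\sT_{v^{-1}}$ then shows
that $\omega_4w\omega_4^{-1}\in\Delta$. So by Lemma~\ref{lem:entries}(a) and (b),
$\Delta$ contains
\begin{gather*}
(y_1\,y_2),\quad(y_5\,x_1),\quad(x_2\,x_3),\quad(y_4\,y_5)(x_4\,x_5),\quad
(y_3\,y_4)(x_3\,x_4)\qquad(\text{from }\omega_2),\\
(y_3\,y_4),\quad(x_4\,x_5),\quad(y_2\,y_3)(x_2\,x_3),\quad(y_1\,y_2)(x_1\,x_2)
\qquad(\text{from }\omega_4).
\end{gather*}
It therefore contains all transpositions of neighbours in the list
$y_1,\dots,y_5,x_1,\dots,x_5$, and is the full symmetric group.

We obtain a polynomial $D$ whose type $w$ is a $10$-cycle and for which
$\overline D_{22}\ne0$. The same construction works for all $Q$, so the degree $m$
of $\Pi_2D\Pi_2$ does not depend on $Q$. Since $\varphi$ fixes each $f_a$,
\[
\ev\tr(\Pi_2D\Pi_2\varphi,M_n)=\overline D_{22}\ne0 .
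\]
Expand $\Pi_2D\Pi_2$ into monomials and apply Lemma~\ref{lem:multiplicity} to each.
Only the monomials with $s_{i_1}\cdots s_{i_s}=w$ contribute, so one of them has the
required property.
\end{proof}

\section{The main results}

We return to the notation of the first section.

\begin{thm}\label{thm:main}
Let $\theta$ and $\theta'$ be arbitrary characters of $T^F$ and $T'^F$, and let $U$
and $U'$ be chambers for $T$ and $T'$.
\begin{enumerate}
\item We have
\[
\langle\tilde R_{T,U}^\theta,\tilde R_{T',U'}^{\theta'}\rangle
=\langle\tilde R_{T,U}^\theta,R_{T',U'}^{\theta'}\rangle=|W(\theta,\theta')| .
\]
\item If $U$ is $\theta$-admissible, then $R_{T,U}^\theta=\tilde R_{T,U}^\theta$. In
particular $\langle R_{T,U}^\theta,R_{T',U'}^{\theta'}\rangle=|W(\theta,\theta')|$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathbf u=(U_1,\dots,U_m)$ be either $(U,U^-)$ or, if $U$ is
$\theta$-admissible, $(FU)$. Let $\mathbf u'=(U'_1,\dots,U'_{m'})$ be any non-empty
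sequence of chambers for $T'$. We shall prove that
\begin{equation}\label{eq:goal}
\langle R_{\mathbf u}^\theta,R_{\mathbf u'}^{\theta'}\rangle=|W(\theta,\theta')|.
\end{equation}
This contains (a). In the situation of (b), it shows that
$R_{T,U}^\theta-\tilde R_{T,U}^\theta$ has norm zero.

Let $Z=\prod_iU_i\times\prod_jU_j'\times G$. For a point $((u_i),(u_j'),y)$ of $Z$
write $u=u_1\cdots u_m$ and $u'=u'_1\cdots u'_{m'}$. Setting $y=g^{-1}g'$ gives a
bijective morphism from $G^F\backslash(S_{\mathbf u}\times S_{\mathbf u'})$ to the
subvariety $\Sigma$ of $Z$ defined by $u^{-1}yu'=F(y)$. The group $T\times T'$ acts
on $Z$, by conjugation on the $u_i$ and $u'_j$, and by $y\mapsto tyt'^{-1}$. By the
K\"unneth formula, the left side of \eqref{eq:goal} is the multiplicity of
$\theta^{-1}\boxtimes\theta'$ in $H_c^*(\Sigma)$.

We apply Lemma~\ref{lem:Shintani} with $J=T\times T'$, $Y=G$, $\pi_0=y$,
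$\pi_1=u^{-1}yu'$ and $\eta=\theta\boxtimes\theta'^{-1}$. The equation to be counted
is $y=u\tau F(y)\tau'^{-1}u'^{-1}$. Define $E'_V$ from $(T',\theta')$ as $E_V$ was
defined from $(T,\theta)$. The function in the lemma is then
$\prod_i|U_i^{F^n}|\prod_j|U_j'^{F^n}|$ times the trace of the linear map
\[
\Theta(y)=E_{U_1}\cdots E_{U_m}\,F(y)\,E'_{U'_{m'}}\cdots E'_{U'_1}
\]
on $\cB$, or equivalently on $E_{U_1}\cB E'_{U_1'}$. The first factor is an
exponential function of $n$, with image $1$ under $\ev$. Hence
$\langle R_{\mathbf u}^\theta,R_{\mathbf u'}^{\theta'}\rangle=\ev\tr\Theta$.

By Lemma~\ref{lem:kernel}, $\Theta$ preserves the subspace $K=K_{U_1}E'_{U'_1}$. We
claim that it is nilpotent on $K$. Let $y\in K$. If $\mathbf u=(U,U^-)$, then
$E_{U^-}F(y)\in K_{U^-}$, so $\Theta(y)=0$. If $\mathbf u=(FU)$, then
\[
\Theta^{d+1}(y)\in F(E_UE_{FU}\cdots E_{F^dU}K_{F^dU}),
\]
which is zero for large $d$ by Lemma~\ref{lem:nilpotent}. So we may compute the
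trace modulo $K$.

Let $W_*$ be the set of $w\in W(T,T')$ with $\theta_n\circ\Ad(\hat w)=\theta'_n$. It
is $F$-stable, and it is independent of $n$ because the norm maps are surjective
and transitive. Put $b_w=E_{U_1}\hat we_{U_1'}$. Then $b_wE'_{U_1'}$ is $b_w$ if
$w\in W_*$, and $0$ otherwise. By Lemma~\ref{lem:basis}, the $b_w$ with $w\in W_*$
form a basis of $E_{U_1}\cB E'_{U_1'}/K$. For $w\in W_*$,
\[
\Theta(b_w)=E_{U_1}\cdots E_{U_m}E_{FU_1}\,F(\hat w)\,e_{FU_1'}e_{U'_{m'}}\cdots
e_{U_1'} .
\]
Moving $F(\hat w)$ to the right turns the chambers for $T'$ into chambers for $T$.
So Lemma~\ref{lem:straighten} gives
\[
\Theta(b_w)\equiv\sum_\nu c_\nu(n)\,E_{U_1}\nu F(\hat w)e_{U_1'}\pmod{K_{U_1}}.
\]
Write $\nu F(\hat w)=t\hat v$ with $t\in T^{F^{n_0}}$. The term indexed by $\nu$ is
then $c_\nu(n)\theta_{n_0}(t)^{n/n_0}b_v$. Therefore the coefficient of $b_w$ in
$\Theta(b_w)$ lies in $\cE$, and its image under $\ev$ is $1$ if $F(w)=w$ and $0$
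otherwise. Thus $\ev\tr\Theta=|W_*^F|$.

If $F(w)=w$, then $\Ad(\hat w):T'\to T$ commutes with $F$, and hence with the norm
maps. So $W_*^F=W(\theta,\theta')$, which proves \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:main}
Let $\theta$ be any character of $T^F$.
\begin{enumerate}
\item The virtual representation $\tilde R_T^\theta=\tilde R_{T,U}^\theta$ does not
depend on $U$. It is irreducible up to sign if and only if $W(\theta,\theta)=\{1\}$.
\item We always have
$\langle R_{T,U}^\theta,R_{T,U}^\theta\rangle\ge|W(\theta,\theta)|$. Equality holds
if and only if $R_{T,U}^\theta=\tilde R_T^\theta$, and also if and only if $(*)$
holds for all $(T',U',\theta')$.
\item Formula $(*)$ holds for all $(T',U',\theta')$ in each of the following cases:
\begin{itemize}
\item all roots are $\theta$-regular, and $U$ is arbitrary;
\item all roots fixed by $F$ are $\theta$-regular, and $U$ is the chamber of
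Lemma~\ref{lem:exist};
\item $T$ is elliptic, and $U$ is convex.
\end{itemize}
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}(a), the difference
$\tilde R_{T,U}^\theta-\tilde R_{T,V}^\theta$ has norm zero, and
$R_{T,U}^\theta-\tilde R_T^\theta$ is orthogonal to $\tilde R_T^\theta$. This gives
(a) and (b).

For (c) we must check that $U$ is $\theta$-admissible. In the first case
$P(U)=\emptyset$, and the second case is Lemma~\ref{lem:exist}. In the third case
put $\Psi_i=\Phi(U)\cap\dots\cap\Phi(F^iU)$. This set is closed under addition of
roots. So is $\Phi(U)\setminus\Psi_i$, by the definition of convexity in
\cite{IN,LNY}. Hence $\Psi_i=\Phi(U)\cap\Phi(V_i)$ for some chamber $V_i$. As $T$ is
elliptic, every $F$-orbit of roots has sum zero, so $\Psi_i=\emptyset$ for large
$i$.
\end{proof}

\begin{prop}\label{pro:split}
Suppose that $\mathbf T$ is split over $A_0$. Then
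$\langle R_{T,U}^\theta,R_{T,U}^\theta\rangle=|W(\theta,\theta)|$ if and only if all
roots are $\theta$-regular.
\end{prop}

\begin{proof}
Sufficiency is part of Corollary~\ref{cor:main}. For the converse take $T'=T$ and
$n=n_0=1$. As $U$ is $F$-stable, $R_{T,U}^\theta$ is induced from $(TU)^F$. By
Lemma~\ref{lem:basis},
\[
\langle R_{T,U}^\theta,R_{T,U}^\theta\rangle=\dim E_U\cB E_U
=|W(\theta,\theta)|+\dim K_UE_U .
\]
Suppose that $I_\alpha\ne0$, and let $V$ be a chamber for which $-\alpha$ is simple.
By \eqref{eq:inK}, $K_V$ contains $E_V(1-e_I)$. This is non-zero, because
$p_\alpha(I_\alpha)$ meets $TV$ trivially. The dimension of $E_V\cB$ does not depend
on $V$, and by Lemma~\ref{lem:kernel} neither does that of $E_V\cB/K_V$. So $K_U$ is
a non-zero direct summand of $E_U\cB$, and
$K_UE_U=\mathrm{Hom}_{\cB}(E_U\cB,K_U)\ne0$.
\end{proof}

\begin{rem*}
Let $A_0=\FF_q[x,y]/(x,y)^2$, and let $\mathbf T$ be the diagonal torus of $\SL_2$.
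Any $\theta$ which is non-trivial on $(T^1)^F\cong\FF_q^2$ is regular in the sense
of \cite{St}. But its kernel contains an $\FF_q$-line, so $I_\alpha\ne0$ and $(*)$
fails. In this example the map $\lambda_z$ in the proof of \cite[Theorem~3.1]{St}
goes from a line to a plane, and so is not an isomorphism.
\end{rem*}

Finally we show that the hypothesis on $U$ cannot be dropped for elliptic tori.

\begin{thm}\label{thm:counter}
There is an integer $m$ such that the following holds for every $q$. Let
$A_0=\FF_q[\epsilon]/(\epsilon^2)$, and let $\mathbf G$ be the base change to $A_0$
of $\mathrm{Res}_{\FF_{q^m}/\FF_q}\GL_{10}$. Then there are an elliptic maximal
torus $T$ and a chamber $U$ such that $R_{T,U}^1$ has an irreducible constituent
which is non-trivial on $(G^1)^F$. For this pair,
\[
\langle R_{T,U}^1,R_{T,U}^1\rangle>|W(T,T)^F|,
\]
and $R_{T,U}^1\ne R_{T,V}^1$ for some other chamber $V$.
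\end{thm}

\begin{proof}
Take $m$ as in Lemma~\ref{lem:word}, put $Q=q^m$, and let $\mathbf i$ be the word
given by that lemma. We use the well-known device (cf.~\cite{DMR}) of viewing the
variety of a word as an ordinary Deligne--Lusztig variety for a product of groups.
Put $w_j=s_{i_j}$ for $j\le s$, and $w_j=1$ for $s<j\le m$. We have
$G=\GL_{10}(A)^m$ and
\[
F(g_1,\dots,g_m)=(F_0g_2,\dots,F_0g_m,F_0g_1),
\]
where $F_0$ is the standard Frobenius map over $\FF_q$. The first projection
identifies $G^F$ with $\GL_{10}(\FF_Q[\epsilon]/(\epsilon^2))$.

Choose $g\in G$ such that $g^{-1}F(g)$ is the tuple of permutation matrices
$(w_1,\dots,w_m)$. Let $T$ and $U$ be the conjugates by $g$ of the diagonal torus
and the upper unitriangular group. Then $T$ is $F$-stable. It is elliptic because
$w_1\cdots w_m$ is a $10$-cycle.

Let $X$ be the variety of tuples $(\ff_1,\dots,\ff_m)$ of flags over $A$ such that
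$\ff_j$ and $F_0\ff_{j+1}$ are in relative position $w_j$, the indices being read
modulo $m$. Here position $1$ means equality, and position $s_i$ is the relation
used to define $X_{\mathbf i}$. As in \cite[\S1]{DL}, Lang's theorem for $T$ shows
that the projection $G\to G/TU$ maps $S_{(FU)}/T^F$ onto $X$, with fibres
isomorphic to the affine space $U\cap FU$. Hence $R_{T,U}^1=H_c^*(X)$. The map
\[
(\ff_1,\dots,\ff_m)\longmapsto(\ff_1,F_0\ff_2,\dots,F_0^{m-1}\ff_m,F_0^m\ff_1)
\]
is a $G^F$-equivariant bijective morphism $X\to X_{\mathbf i}$. Therefore
$R_{T,U}^1=H_c^*(X_{\mathbf i})$.

By Lemma~\ref{lem:word}, some irreducible constituent of $R_{T,U}^1$ contains the
character $\psi\circ\mu$ of $J^\varphi$. This character is non-trivial on
$(G^1)^F$, which proves the first assertion.

The quotient $(G^1)^F\backslash S_{(FU)}$ maps onto the corresponding variety for
$G_1$, with fibres isomorphic to the affine space $F(U)^1$. So the
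$(G^1)^F$-invariant part of $R_{T,U}^1$ is the classical virtual representation
$R_{T_1}^1$. Its scalar product with itself is $|W(T,T)^F|$, by \cite[6.8]{DL}. The
remaining part is non-zero and orthogonal to it, and this gives the inequality.
Finally, $F$ fixes no root of $T$. So by Corollary~\ref{cor:main} there is a chamber
$V$ with $\langle R_{T,V}^1,R_{T,V}^1\rangle=|W(T,T)^F|$.
\end{proof}

\end{document}
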